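\documentclass[final,1p,times]{elsarticle}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{\it Remark}[section]
\newcommand{\R}{\mathrm{Re}\,}
\newcommand{\I}{\mathrm{Im}\,}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\newcommand{\z}{\mathbf{z}}

\begin{document}

\begin{frontmatter}

\title{Small-dispersion scattering data for the Benjamin-Ono equation with general potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the small-dispersion asymptotics of the reflection coefficient, the individual eigenvalues, and the phase constants of the Benjamin-Ono equation for real potentials that need not be rational, analytic, of one sign, or single-lobed. The formulae hold at almost every spectral level for decaying potentials in $H^s$, $s>1$, and they come with rates for smooth potentials. All the data are governed by one polynomial, the partition function of an Ising ferromagnet whose couplings are given by cross-ratios of turning points. It follows that distinct wells interact at leading order, that the phase constants need not converge, and that Matsuno's formula for the modulus of the reflection coefficient holds pointwise in the bulk only when there are exactly two turning points.
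\end{abstract}

\end{frontmatter}

\section{Introduction}

The Benjamin-Ono (BO) equation
\begin{equation}\label{BO}
u_t+2uu_x+\epsilon\mathcal{H}[u_{xx}]=0,\qquad
\mathcal{H}[u](x):=\frac1\pi\,\pv\int_{-\infty}^\infty\frac{u(s)}{s-x}\,ds,
\end{equation}
is a model for long internal waves in deep fluids \cite{Benjamin,Ono}. When $\epsilon>0$ is small, a fixed initial condition $u_0$ steepens and breaks into rapid oscillations. The scattering transform \cite{FA,Wu16,Wu17,FR} resolves $u_0$ into solitons and radiation. Its eigenvalues give the speeds of the solitons, its phase constants give their positions, and its reflection coefficient $\beta$ describes the radiation. One would like to read these data off the graph of $u_0$ as $\epsilon\to0$.

Arguing from conservation laws, Matsuno \cite{Matsuno81,Matsuno82} predicted that the eigenvalues have density $|\{u_0>-\lambda\}|/(2\pi\epsilon)$ and that
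\begin{equation}\label{Matsuno}
\epsilon|\beta(\lambda)|^2\to2\pi\lambda\,|\{u_0<-\lambda\}|,\qquad\lambda>0,
\end{equation}
where $|\cdot|$ applied to a set is Lebesgue measure. Miller and Xu \cite{MX} proposed a formula for the phase constants of single-lobed data. Miller and Wetzel \cite{MW} proved these formulae, found the phase of $\beta$, and located the eigenvalues to within $O(\epsilon^2)$, for \emph{rational} potentials with a \emph{single extremum}. They applied steepest descent to the exact formulae of \cite{MWrational}. This requires a suitable system of contours, which they constructed for sums of Lorentzians of one sign under a nondegeneracy condition.

Gassot \cite{Gassot} adapted that method to bell-shaped trigonometric polynomials on the torus, where Moll \cite{Moll} had obtained weak spectral asymptotics for bounded data. The solution of \eqref{BO} has since been studied through an explicit formula that bypasses the scattering data. This gives its weak limit for general data \cite{Gerard} and its oscillations for rational data \cite{BGGM}. To our knowledge, the results of \cite{MW} are still the most precise ones for the scattering data on the line.

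In this paper we remove the rationality, the condition of a single extremum, and the hypothesis on contours. We obtain the reflection coefficient (Theorem~\ref{thm-beta}), each eigenvalue together with its exact index (Theorem~\ref{thm-eig}), and the phase constants and eigenfunctions (Theorem~\ref{thm-gamma}). For rational single-lobed data we recover the formulae of \cite{MW} with the same errors, and we add a rate for the phase constants. With several lobes the answers are different. The eigenvalues are not obtained by quantizing each well separately, the phase constants oscillate, and the limit in \eqref{Matsuno} exists at a regular level only if $\{u_0<-\lambda\}$ is connected (Corollary~\ref{cor-Matsuno}). We do not treat critical values of $-u_0$ or the hard edge $\lambda=0$.

We replace complex saddle points by a Wiener-Hopf factorization of $\lambda+u_0$ with its real zeros divided out. This device is familiar for Toeplitz matrices with single-loop symbols \cite{DIK,BBGM}, and the limits of our Jost solutions have the form of the generalized eigenfunctions of Toeplitz operators studied in \cite{SY}. The main step is an a priori estimate, based on an inequality of Calder\'on type \cite{Calderon}, that reduces the scattering problem to finding one polynomial. The indices of the eigenvalues are then fixed by an oscillation theorem.

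\section{Direct Scattering for General Initial Data}

Throughout, $u_0$ is real and
\begin{equation}\label{class}
u_0\in H^1(\mathbb{R}),\qquad xu_0\in H^1(\mathbb{R}).
\end{equation}
In particular $u_0$ and $u_0'$ are integrable, and we set
\[
M:=\int_{-\infty}^\infty u_0(s)\,ds,\qquad h(x;\lambda):=\lambda x+\int_{-\infty}^xu_0(s)\,ds.
\]
Let $\mathcal{C}^\pm$ be the orthogonal projections of $L^2(\mathbb{R})$ onto the Hardy spaces $H^\pm$ of the half-planes $\mathbb{C}^\pm$. We write $H^\infty(\mathbb{C}^\pm)$ for the bounded analytic functions, and $F^*(x):=\overline{F(\bar x)}$.

The Lax operator is $\mathcal{L}:=-i\epsilon\partial_x-\mathcal{C}^+u_0\mathcal{C}^+$ on $H^+$. The facts in this section are due to Wu \cite{Wu16,Wu17}; see also \cite[Theorem 3.1, Lemma 3.2, and (2.4)]{FR}. They are stated there for $\epsilon=1$, and we apply them to $u_0/\epsilon$ and $\lambda/\epsilon$.

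The spectrum of $\mathcal{L}$ consists of $[0,\infty)$ and finitely many simple eigenvalues $\lambda_1<\lambda_2<\dots<0$. Off the spectrum, the \emph{Jost solution} is
\[
W(\cdot\,;\lambda):=1+(\mathcal{L}-\lambda)^{-1}\mathcal{C}^+u_0\in1+H^1(\mathbb{R}).
\]
For $\lambda>0$, $W$ denotes its boundary value from $\I\lambda>0$. In both cases $W$ belongs to $H^\infty(\mathbb{C}^+)$, is locally absolutely continuous on $\mathbb{R}$, tends to $1$ as $x\to-\infty$, and satisfies
\begin{equation}\label{ode}
i\epsilon W'+(\lambda+u_0)W=\Psi,\qquad\Psi:=\lambda+\mathcal{C}^-(u_0W).
\end{equation}
The scattering data, normalized as in \cite{MW}, are the following.

\paragraph{Continuous spectrum for $\lambda>0$}
The reflection coefficient is $\beta(\lambda):=\frac i\epsilon\int u_0We^{-i\lambda x/\epsilon}dx$. Equivalently,
\begin{equation}\label{beta-def}
W(x;\lambda)=1+\beta(\lambda)e^{i\lambda x/\epsilon}+o(1),\qquad x\to+\infty.
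\end{equation}

\paragraph{Discrete spectrum for $\lambda<0$}
Each $\lambda_k$ has an eigenfunction $\Phi_k$ with $x\Phi_k-1\in H^1(\mathbb{R})$, and $\|\Phi_k\|_2^2=2\pi|\lambda_k|/\epsilon$. The phase constant $\gamma_k$ is defined by the Laurent expansion
\begin{equation}\label{laurent}
W(x;\lambda)=\Big(x+\gamma_k-\frac{i\epsilon}{\lambda-\lambda_k}\Big)\Phi_k(x)+O(\lambda-\lambda_k),
\end{equation}
whose remainder is measured in $H^1(\mathbb{R})$. One has $\I\gamma_k=-\epsilon/(2\lambda_k)$.

\section{Regular Levels}

\subsection{Turning Points and Factorization}

We identify $\mathbb{R}\cup\{\infty\}$ with the unit circle $\mathbb{T}$, and $\mathbb{C}^+$ with the unit disc, by
\[
\tau=e^{it}=\frac{i-x}{i+x},\qquad x=\tan(t/2).
\]
A prime on a function of $x$ always means $d/dx$. For $1<r\le2$ let $X$ be the Banach algebra of absolutely continuous functions on $\mathbb{T}$ with $\partial_tF\in L^r(\mathbb{T})$. Its norm controls $\|F\|_{BV}:=\|F\|_\infty+\|F'\|_{L^1(\mathbb{R})}$. The projection $\mathcal{P}_-$ onto negative powers of $\tau$ is bounded on $X$. By \eqref{class}, $u_0\in X$. We call $u_0$ \emph{smooth} if also $u_0\in C^\infty(\mathbb{T})$. Schwartz functions and integrable rational functions are smooth.

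\begin{defn}
A level $\Lambda\in\mathbb{R}\setminus\{0\}$ is regular if $w:=\Lambda+u_0$ has finitely many real zeros, called turning points, and at each of them, say $y$, the derivative $u_0'(y)$ exists and is nonzero, and
\begin{equation}\label{dini}
k_y(x):=\frac{u_0'(x)-u_0'(y)}{x-y}\quad\text{is in $L^r$ near $y$ for some $r>1$.}
\end{equation}
A regular level lies in the bulk if it has at least one turning point.
\end{defn}

\begin{lem}
If $u_0\in H^s_{\mathrm{loc}}$ with $s>1$, then almost every level is regular. If $u_0\in C^{1,\alpha}_{\mathrm{loc}}$ with $\alpha>0$, then every $\Lambda\neq0$ that is not a critical value of $-u_0$ is regular.
\end{lem}

\begin{proof}
The zeros of $w$ form a compact set, which is finite if $u_0'$ exists and is nonzero on it. This gives the second claim. For the first, take $s<2$. By the Gagliardo formula for the $H^{s-1}$ norm and Fubini's theorem, for almost every $y$ the derivative $u_0'(y)$ exists and $|x-y|^{3/2-s}k_y(x)$ is square integrable near $y$. Since $s-\frac32>-\frac12$, H\"older's inequality gives \eqref{dini}. Finally, the absolutely continuous function $u_0$ maps both the exceptional null set and $\{u_0'=0\}$ to null sets.
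\end{proof}

Fix a regular level, and an exponent $r\in(1,2]$ for which \eqref{dini} holds at all turning points. Since $w$ changes sign at each of them, their number is even. Call them $y_1<\dots<y_{2d}$, and set
\begin{equation}\label{psi}
p(x):=\prod_{m=1}^{2d}(x-y_m),\qquad
\psi(y_m):=\frac1{2\pi}\,\pv\int_{-\infty}^\infty\frac{\log|1+u_0(s)/\Lambda|}{y_m-s}\,ds.
\end{equation}

\begin{lem}
There is an invertible element $G$ of $X\cap H^\infty(\mathbb{C}^+)$ with $G(\infty)=1$ such that
\begin{equation}\label{factor}
w=\Lambda\,p\,g\,g^*,\qquad g(x):=G(x)/(x+i)^d.
\end{equation}
If $u_0$ is smooth, then $G\in C^\infty(\mathbb{T})$. The continuous argument of $g$ that vanishes at $+\infty$ satisfies
\begin{equation}\label{argg}
\arg g(-\infty)=-\pi d,\qquad\arg g(y_m)=\psi(y_m)-\frac\pi2(2d-m)-\frac\pi4.
\end{equation}
\end{lem}

\begin{proof}
The function $R:=(1+x^2)^dw/(\Lambda p)$ is positive and continuous on $\mathbb{T}$, with $R(\infty)=1$. Near a turning point $y$,
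\[
\Big(\frac{w(x)}{x-y}\Big)'=k_y(x)-\frac1{(x-y)^2}\int_y^x(s-y)k_y(s)\,ds,
\]
which is in $L^r$ by Hardy's inequality. Hence $\log R\in X$. Write $\log R=\log G+(\log G)^*$ with $\log G\in X\cap H^\infty(\mathbb{C}^+)$ vanishing at $\infty$. This gives \eqref{factor}, and $G$ is smooth if $u_0$ is. For $x\in\mathbb{C}^+$,
\[
\log G(x)=\frac1{2\pi i}\int_{-\infty}^\infty\frac{\log|1+u_0(s)/\Lambda|}{s-x}\,ds-\frac12\sum_{m=1}^{2d}\big(\Log(x-y_m)-\Log(x+i)\big),
\]
because both sides vanish at $i\infty$ and have as real part the Poisson integral of $\frac12\log R$. Near $y_m$ the numerator of the integrand is $\log|s-y_m|$ plus a H\"older continuous function. Letting $x\to y_m$ vertically gives \eqref{argg}.
\end{proof}

\begin{rmk}[Error terms]\label{rmk-errors}
Below, $\eta$ denotes a function of $\epsilon$ such that
\[
\eta\to0\ \text{ as }\epsilon\to0,\qquad\eta=\epsilon\ \text{ if $u_0$ is smooth.}
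\]
All estimates are uniform on compact families of pairs $(u_0,\Lambda)$. By this we mean that $\Lambda\neq0$, the distinct points $y_m$, and $\log R\in X$ range over compact sets, with $C^\infty(\mathbb{T})$ in place of $X$ when $\eta=\epsilon$.

For fixed $u_0\in C^{1,\alpha}_{\mathrm{loc}}$, a compact interval of nonzero noncritical levels is such a family. Indeed, the $x$-derivative of $(u_0(x)-u_0(y))/(x-y)$ is $O(|x-y|^{\alpha-1})$ and is continuous in $y\neq x$, so it depends continuously on $y$ in $L^r_{\mathrm{loc}}$ when $r(1-\alpha)<1$. For smooth $u_0$ the dependence is smooth.
\end{rmk}

\begin{defn}[Wells]
The wells are the bounded components $(a_j,b_j)$, $j=1,\dots,n$, of $\{w>0\}$, numbered from left to right. Their lengths, actions, and phases are
\begin{equation}\label{phases}
\ell_j:=b_j-a_j,\qquad S_j:=\int_{a_j}^{b_j}w(x)\,dx,\qquad\phi_j:=\frac{S_j}\epsilon+\psi(b_j)-\psi(a_j).
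\end{equation}
\end{defn}

If $\Lambda<0$, then $d=n$. If $\Lambda>0$ lies in the bulk, then $d=n+1$, and the wells lie between the outermost turning points $x_-:=y_1$ and $x_+:=y_{2d}$.

\subsection{A Lee-Yang Polynomial}

For $j\neq k$ and $J\subset\{1,\dots,n\}$ put
\[
c_{jk}:=\sqrt{\frac{(a_j-b_k)(b_j-a_k)}{(a_j-a_k)(b_j-b_k)}}\in(0,1),\qquad
c_J:=\prod_{j\in J,\,k\notin J}c_{jk},\qquad\z^J:=\prod_{j\in J}z_j,
\]
and define
\begin{equation}\label{Z}
Z(\z):=\sum_Jc_J\z^J,\qquad
\Pi(x;\z):=\frac1{Z(\z)}\sum_Jc_J\z^J\prod_{j\in J}(x-a_j)\prod_{j\notin J}(x-b_j).
\end{equation}
For $n=0$ both equal $1$. The polynomial $Z$ is the partition function of an Ising ferromagnet with one spin for each well. It enters through the following conditions on a polynomial $q$, in which $P(x):=\prod_j(x-a_j)(x-b_j)$:
\begin{equation}\label{F}
\mathcal{F}_j(q):=z_j\frac{q(a_j)}{|P'(a_j)|^{1/2}}+\frac{q(b_j)}{|P'(b_j)|^{1/2}}=0,\qquad j=1,\dots,n.
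\end{equation}

\begin{lem}\label{lem-LY}
(a) The determinant $\det[\mathcal{F}_j(x^{k-1})]_{j,k=1}^n$ equals $Z(\z)$ times a positive factor independent of $\z$. If $Z(\z)\neq0$, then $\Pi(\cdot\,;\z)$ is the unique monic solution of \eqref{F} of degree $n$.

(b) Suppose that $Z(\z)=0$ and $|z_j|\le1$ for all $j$. Then $|z_j|=1$ for all $j$, the solutions of \eqref{F} of degree less than $n$ are the multiples of one monic polynomial $q$ of degree $n-1$, and
\begin{equation}\label{mu}
\mu_j(\z):=\frac{z_j\partial_jZ(\z)}{\sum_k\ell_kz_k\partial_kZ(\z)}=\frac{|q(a_j)|^2}{|P'(a_j)|}>0,
\end{equation}
the denominator being nonzero.
\end{lem}

The first claim in (b) is a case of the circle theorem of Lee and Yang \cite{LY}. We give a direct proof, which also yields \eqref{mu}.

\begin{proof}
(a) Expand the determinant by multilinearity in the rows. Let $v_j=a_j$ for $j\in J$ and $v_j=b_j$ otherwise, and let $\tilde v_j$ be the other endpoint of the $j$th well. The coefficient of $\z^J$ is
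\[
\frac{\prod_{j<k}(v_k-v_j)}{\prod_j|P'(v_j)|^{1/2}}
=\prod_j\ell_j^{-1/2}\prod_{j<k}\big|(v_j-\tilde v_k)(\tilde v_j-v_k)\big|^{-1/2}.
\]
Its ratio to the coefficient with $J=\emptyset$ is $c_J$. Next consider the determinant with rows $(\mathcal{F}_j(1),\dots,\mathcal{F}_j(x^n))$ and last row $(1,\dots,x^n)$. Every $\mathcal{F}_j$ annihilates it, and the same expansion shows that it is a positive multiple of $Z\Pi$.

(b) Let $q\neq0$ solve \eqref{F} with $\deg q<n$. Put $\alpha_j:=q(a_j)/|P'(a_j)|^{1/2}$ and $m_j:=|\alpha_j|^2$. Since $P'(a_j)<0<P'(b_j)$,
\[
\frac{qq^*}P=\sum_jm_j\Big(\frac{|z_j|^2}{x-b_j}-\frac1{x-a_j}\Big).
\]
The left side is $O(x^{-2})$ at infinity, so $\sum_jm_j(1-|z_j|^2)=0$. Each term of this sum vanishes, and therefore
\begin{equation}\label{qq}
\frac{qq^*}P=\sum_j\frac{m_j\ell_j}{(x-a_j)(x-b_j)}.
\end{equation}
If $m_k=0$, the left side vanishes at $a_k$, where the denominators with $j\neq k$ are positive. This would force $q=0$. Hence all $m_j>0$ and all $|z_j|=1$. By \eqref{qq}, the coefficient of $x^{n-1}$ in $q$ has squared modulus $\sum_jm_j\ell_j>0$. So the solution space is one-dimensional, and $\sum_jm_j\ell_j=1$ when $q$ is monic.

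If $\deg f<n$, the residues of $fq^*/P$ sum to zero, which says that $\sum_j\overline{z_j\alpha_j}\,\mathcal{F}_j(f)=0$. Thus the matrix in (a) has rank $n-1$, right nullvector $q$, and left nullvector $(\overline{z_j\alpha_j})_j$. Its adjugate is a nonzero multiple of their product. Jacobi's formula gives $z_j\partial_jZ=C\,\overline{z_j\alpha_j}\,z_j\alpha_j=Cm_j$ with $C\neq0$, and \eqref{mu} follows.
\end{proof}

\subsection{The Jost Solution}

Let $\Theta(x):=e^{-ih(x;\lambda)/\epsilon}$, and let $\|Q\|$ be the largest modulus of a coefficient of the polynomial $Q$. At a turning point $y$ put
\[
\vartheta(y):=h(y;\lambda)/\epsilon+\arg g(y)+\frac\pi4\sign(u_0'(y)).
\]
If $\lambda=\Lambda+\epsilon\zeta$, then \eqref{argg} gives
\begin{equation}\label{theta}
\vartheta(b_j)-\vartheta(a_j)=\phi_j+\zeta\ell_j,\qquad
\vartheta(x_+)=h(x_+;\lambda)/\epsilon+\psi(x_+)\quad(\Lambda>0).
\end{equation}

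\begin{prop}\label{prop-main}
Let $\Lambda$ be regular and $\lambda=\Lambda+\epsilon\zeta$. If $\Lambda>0$, let $\zeta=0$. If $\Lambda<0$, let $\zeta$ lie in a fixed bounded subset of $\mathbb{C}$ and suppose that $\lambda$ is not an eigenvalue. For small $\epsilon$ there are a monic polynomial $Q$ of degree $d$, and a number $A_I$ for each component $I$ of $\{w\neq0\}$, with the following properties, uniformly in $\zeta$.
\begin{enumerate}
\item On compact subsets of $\mathbb{C}^+$, $pgW=Q+O(\eta\|Q\|)$.
\item On compact subsets of $I$, $\sqrt\epsilon\,\Theta W=A_I+O((\eta+\sqrt\epsilon)\|Q\|)$.
\item If $I$ and $I'$ adjoin the turning point $y$ on the left and right, then
\[
A_{I'}-A_I=-i\,\sign(\Lambda)\sqrt{2\pi|\Lambda|}\;e^{-i\vartheta(y)}\frac{Q(y)}{|p'(y)|^{1/2}}+O(\eta\|Q\|).
\]
\item If $w<0$ on $I$, then $A_I=O(\eta\|Q\|)$.
\item If $\Lambda>0$, then $A_I=O(\eta\|Q\|)$ for the leftmost component, and $A_I=\sqrt\epsilon\,e^{-iM/\epsilon}\beta(\Lambda)+O(\eta\|Q\|)$ for the rightmost one.
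\end{enumerate}
\end{prop}

The proof is in Appendix~\ref{app-main}. Adding the jumps at the two ends of a well, and using property~4 and \eqref{theta}, we obtain
\begin{equation}\label{wells}
e^{i(\phi_j+\zeta\ell_j)}\frac{Q(a_j)}{|p'(a_j)|^{1/2}}+\frac{Q(b_j)}{|p'(b_j)|^{1/2}}=O(\eta\|Q\|),\qquad j=1,\dots,n.
\end{equation}

\section{Continuous Spectrum $\lambda>0$}

For $\Lambda>0$ in the bulk, define a point $\z$ of the open unit polydisc by
\begin{equation}\label{kappa}
z_j:=\kappa_je^{i\phi_j},\qquad\kappa_j:=\sqrt{\frac{(a_j-x_-)(x_+-b_j)}{(b_j-x_-)(x_+-a_j)}}\in(0,1).
\end{equation}
By Lemma~\ref{lem-LY}(b), $|Z(\z)|$ is bounded below independently of $\epsilon$.

\begin{thm}\label{thm-beta}
Let $\Lambda>0$ be regular. If $\Lambda$ lies in the bulk, then
\begin{equation}\label{beta}
\beta(\Lambda)=-i\sqrt{\frac{2\pi\Lambda(x_+-x_-)}\epsilon}\;
e^{i(M-h(x_+;\Lambda))/\epsilon-i\psi(x_+)}\Big(\frac{\Pi(x_+;\z)}{\sqrt{P(x_+)}}+O(\eta)\Big).
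\end{equation}
Otherwise $\beta(\Lambda)=O(\eta/\sqrt\epsilon)$, and $\beta(\Lambda)$ is exponentially small if $u_0$ is rational.
\end{thm}

\begin{proof}
In the bulk, properties 3--5 of Proposition~\ref{prop-main} give $Q(x_-)=O(\eta\|Q\|)$. Write $Q=(x-x_-)\tilde Q+Q(x_-)$. Since $p=(x-x_-)(x-x_+)P$, relation \eqref{wells} becomes $\mathcal{F}_j(\tilde Q)=O(\eta\|Q\|)$, with $\z$ given by \eqref{kappa}. Lemma~\ref{lem-LY}(a) yields
\[
Q=Q^0+O(\eta\|Q\|),\qquad Q^0:=(x-x_-)\Pi(x;\z).
\]
As $Q^0$ is bounded and $\eta\to0$, it follows that $\|Q\|=O(1)$. Properties 3--5 at $x_+$, together with \eqref{theta} and $p'(x_+)=(x_+-x_-)P(x_+)$, now give \eqref{beta}.

Outside the bulk $Q=1$ and there is only one component, so property~5 gives the stated bound. By \eqref{ode}, $(\Theta(W-\Psi/w))'=-\Theta(\Psi/w)'$. Suppose that $u_0$ is rational. Then $\Psi-\Lambda$ is the sum of the principal parts of $u_0W$ in $\mathbb{C}^+$, whose coefficients are $O(\epsilon^{-1/2})$ by \eqref{apriori} below. Thus $e^{-iM/\epsilon}\beta=-\int\Theta(\Psi/w)'dx$. Since $h'=w$ is bounded below on $\mathbb{R}$, we can move the contour to a line $\I x=-\delta$ on which $\I h\le-c<0$.
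\end{proof}

For $n=0$ the last factor in \eqref{beta} is $1+O(\eta)$, and we recover the formula of \cite{MW}. For $n\ge1$ its modulus oscillates.

\begin{cor}[Range of validity of Matsuno's modulus formula]\label{cor-Matsuno}
Let $\Lambda>0$ be a regular level in the bulk. Then
\begin{equation}\label{modulus}
\frac{\epsilon|\beta(\Lambda)|^2}{2\pi\Lambda}=|\{u_0<-\Lambda\}|+2\,\R\sum_{j=1}^n\ell_j\frac{z_j\partial_jZ(\z)}{Z(\z)}+O(\eta).
\end{equation}
The second term is an almost periodic function of $1/\epsilon$ with mean zero. The left side has a limit as $\epsilon\to0$ if and only if $\{u_0<-\Lambda\}$ is an interval.
\end{cor}

\begin{proof}
Up to $O(\eta)$, the left side is the residue of $Q^0(Q^0)^*/p$ at $x_+$. The residue at $x_-$ is zero. Those at $a_j$ and $b_j$ cancel, because $Q^0$ satisfies \eqref{wells} exactly and $p'(a_j)p'(b_j)<0$. The residue at $x_+$ therefore equals the coefficient of $1/x$ at infinity. This is $\sum_my_m+2\,\R Q^0_{d-1}$, where by \eqref{Z} the subleading coefficient of $Q^0$ is
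\[
Q^0_{d-1}=-x_--\sum_jb_j+f(\z),\qquad f:=Z^{-1}\sum_j\ell_jz_j\partial_jZ.
\]
Since $x_+-x_--\sum_j\ell_j=|\{u_0<-\Lambda\}|$, we obtain \eqref{modulus}.

The Taylor series of $f$ has no constant term and converges absolutely at \eqref{kappa}. All $S_j$ are positive, so $f(\z)$ is almost periodic in $1/\epsilon$ with strictly positive frequencies. If $n\ge1$ it is not identically zero, because its numerator contains exactly one term of frequency $\sum_jS_j$. Then $\R f(\z)$ is a nonzero almost periodic function with mean zero, and it has no limit.
\end{proof}

Thus Matsuno's value is always correct on average. This is consistent with his derivation, since the conservation laws involve only integrals of $|\beta|^2$.

\section{Discrete Spectrum $\lambda<0$}

\subsection{Asymptotic Evans Function and Eigenvalues}

Let $\Lambda<0$ be a regular level in the bulk, so that $p=P$. We will show that the eigenvalues near $\Lambda$ are described by the zeros of
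\begin{equation}\label{D}
D(\zeta):=Z(\z(\zeta)),\qquad z_j(\zeta):=e^{i(\phi_j+\zeta\ell_j)}.
\end{equation}
These zeros are real and simple, by Lemma~\ref{lem-LY}(b) and the symmetry $Z(\z)=z_1\cdots z_nZ(1/z_1,\dots,1/z_n)$. By compactness of the torus, $|D'|$ is bounded below at the zeros, so they are separated uniformly in $\epsilon$. By compactness and Hurwitz's theorem, $|D|$ is uniformly bounded below for bounded $\zeta$ at any fixed distance from the zeros.

To label the zeros, take the branch of $\log Z$ in the unit polydisc that vanishes at the origin. For real $\zeta$ with $D(\zeta)\neq0$ put
\begin{equation}\label{nu}
\nu(\zeta):=\frac1{2\pi}\sum_{j=1}^n(\phi_j+\zeta\ell_j)-\frac1\pi\I\log Z(\z(\zeta)).
\end{equation}
The symmetry of $Z$ shows that $\nu$ is an integer. Passing above a zero of $D$ from left to right lowers $\arg D$ by $\pi$, so $\nu$ increases by one at each zero. The polynomial $s\mapsto Z(s\z)$ is a product of $n$ factors $1-s/s_i$ with $|s_i|\ge1$, whence
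\begin{equation}\label{logZ}
|\I\log Z|\le n\pi/2.
\end{equation}
For $k\in\mathbb{Z}$, \emph{let $\zeta_k$ be the zero of $D$ at which $\nu$ jumps from $k-1$ to $k$}. It depends continuously on the phases and the turning points. By \eqref{logZ} it is bounded whenever $2\pi k-\Sigma$ is, where $\Sigma:=\sum_j\phi_j$.

We need to count the eigenvalues directly in one special situation. The following is proved in Appendix~\ref{app-count}.

\begin{prop}\label{prop-count}
Let $u_0\in C_c^\infty(\mathbb{R})$, and let $\Lambda<0$ be a regular level in the bulk. If $\epsilon\to0$ along a sequence for which $e^{i\phi_j}\to1$ for every $j$, then the number of eigenvalues below $\Lambda$ is $\Sigma/(2\pi)+o(1)$.
\end{prop}

\begin{thm}[Approximation of eigenvalues]\label{thm-eig}
Let $\Lambda<0$ be a regular level in the bulk, and fix $K>0$. For small $\epsilon$ and every integer $k$ with $|2\pi k-\Sigma|\le K$, the $k$th eigenvalue exists and
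\begin{equation}\label{eig}
\lambda_k=\Lambda+\epsilon\zeta_k+O(\epsilon\eta).
\end{equation}
If $u_0\in C^{1,\alpha}_{\mathrm{loc}}$, this holds uniformly on compact intervals of such levels.
\end{thm}

Since $K$ is arbitrary and the $\lambda_k$ are ordered, \eqref{eig} accounts for all eigenvalues within $O(\epsilon)$ of $\Lambda$.

\begin{proof}
\emph{Localization.} Let $\delta>0$ be less than a quarter of the minimal spacing of the zeros of $D$. Let $\zeta$ be bounded and at distance at least $\delta/2$ from them, and suppose that $\Lambda+\epsilon\zeta$ is not an eigenvalue. By \eqref{wells} and Lemma~\ref{lem-LY}(a), $Q=\Pi+O(\eta\|Q\|)$. Hence $\|Q\|=O(1)$ and
\begin{equation}\label{WPi}
Q=\Pi(\cdot\,;\z(\zeta))+O(\eta),\qquad
p(x)g(x)W(x;\Lambda+\epsilon\zeta)=\Pi(x;\z(\zeta))+O(\eta),
\end{equation}
for $x$ in a fixed closed disc $\mathcal{D}\subset\mathbb{C}^+$. By \eqref{laurent}, $W$ is unbounded on $\mathcal{D}$ as $\lambda$ approaches an eigenvalue. So for small $\epsilon$, every eigenvalue $\Lambda+\epsilon\zeta$ with $\zeta$ bounded satisfies $|\zeta-\zeta_k|<\delta$ for some $k$.

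The coefficient of $x^{n-1}$ in $\Pi$ is $-\sum_jb_j-iD'/D$. The residue of $\Pi$ at $\zeta_k$ has degree less than $n$ and solves \eqref{F}, so it equals $-iq$, with $q$ as in Lemma~\ref{lem-LY}(b). Integrating \eqref{WPi} over $|\zeta-\zeta_k|=\delta$ shows that this circle encloses at least one eigenvalue.

\emph{Counting.} Choose $\tilde u\in C_c^\infty(\mathbb{R})$ such that $\Lambda+\tilde u$ has the same zeros as $w$, all simple, and has rationally independent actions. Along the segment from $u_0$ to $\tilde u$ the function $R$ varies affinely and stays positive. The segment is therefore a compact family in the sense of Remark~\ref{rmk-errors}. For the uniform statement, attach it to one end of the interval of levels. In either case we have a continuous path of pairs, parametrized by $s\in[0,1]$.

For large $k$, let $\mathcal{E}_k$ be the set of $(s,\epsilon)$ with $|2\pi k-\Sigma|\le K+2\pi$. Since $\Sigma$ is an increasing affine function of $1/\epsilon$ with coefficients continuous in $s$, this set is connected, and $\epsilon=O(1/k)$ on it. On $\mathcal{E}_k$ the point $\Lambda+\epsilon(\zeta_k+\zeta_{k+1})/2$ varies continuously and is never an eigenvalue. The operator $\mathcal{L}/\epsilon$ varies by a norm-continuous bounded perturbation. Hence the number $N_k$ of eigenvalues below that point is constant on $\mathcal{E}_k$. The sets $\mathcal{E}_{k-1}$ and $\mathcal{E}_k$ intersect, so the first step gives $N_k\ge N_{k-1}+1$. That is, $N_k-k$ is nondecreasing.

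For $\tilde u$, Kronecker's theorem provides a sequence $\epsilon\to0$ with all $e^{i\phi_j}\to1$. Since $Z$ has positive coefficients, $\log Z(\z(0))$ has a finite real limit along it. Thus $0$ stays away from the zeros of $D$, and $k:=\nu(0)=\Sigma/(2\pi)+o(1)$. By the first step, $N_k$ is then the number of eigenvalues below $\Lambda$. Proposition~\ref{prop-count} gives $N_k=k$ for arbitrarily large $k$, and by monotonicity for all large $k$. So when $|2\pi k-\Sigma|\le K$, the circle around $\zeta_k$ encloses exactly one eigenvalue, namely $\lambda_k$.

\emph{Location.} Put $\tilde\zeta_k:=(\lambda_k-\Lambda)/\epsilon$. Integrate \eqref{WPi} over the circle against $1$ and against $\zeta-\zeta_k$. By \eqref{laurent}, on $\mathcal{D}$,
\begin{equation}\label{Phi}
pg\Phi_k=q+O(\eta),\qquad(\tilde\zeta_k-\zeta_k)\,pg\Phi_k=O(\eta).
\end{equation}
As $q$ is monic, $\tilde\zeta_k-\zeta_k=O(\eta)$.
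\end{proof}

\begin{cor}[Matsuno's density formula with bounded remainder]
The number $N(\Lambda)$ of eigenvalues below a regular level $\Lambda<0$ in the bulk satisfies
\[
\Big|N(\Lambda)-\frac1{2\pi\epsilon}\int_{-\infty}^\infty(\Lambda+u_0)_+\,dx-\frac1{2\pi}\sum_{j=1}^n\big(\psi(b_j)-\psi(a_j)\big)\Big|\le\frac n2+O(\eta).
\]
\end{cor}

\begin{proof}
By \eqref{eig}, $\nu(-C\eta)\le N(\Lambda)\le\nu(C\eta)$ for a suitable $C$. Apply \eqref{logZ}.
\end{proof}

\begin{cor}[One well]
Let $u_0\in C^{1,\alpha}_{\mathrm{loc}}$. Uniformly for $\lambda_k$ in a compact interval of negative noncritical levels with one well $(a,b)$,
\[
\frac1\epsilon\int_a^b(\lambda_k+u_0)\,dx+\psi(b)-\psi(a)=2\pi\Big(k-\frac12\Big)+O(\eta),
\]
where $a$, $b$, and $\psi$ are evaluated at $\Lambda=\lambda_k$.
\end{cor}

\begin{proof}
Here $Z=1+z_1$, so $\phi_1+\zeta_k\ell_1=2\pi(k-\frac12)$. Take $\Lambda=\lambda_k$. The previous corollary shows that $2\pi k-\Sigma$ is bounded, and \eqref{eig} gives $\zeta_k=O(\eta)$.
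\end{proof}

This is the quantization rule of \cite{MW}, with its integer identified. For $n\ge2$ the zeros of $D$ are in general not periodic. They are examples of the Fourier quasicrystals that Kurasov and Sarnak \cite{KS} constructed from Lee-Yang polynomials.

\subsection{Phase Constants}

The numbers $\mu_j\ell_j$ defined by \eqref{mu} are positive and sum to one. They are the shares of an eigenfunction carried by the wells.

\begin{thm}\label{thm-gamma}
In the setting of Theorem~\ref{thm-eig}, let $\mu_j:=\mu_j(\z(\zeta_k))$. Then
\begin{equation}\label{gamma}
\gamma_k=-\sum_{j=1}^n\mu_j\ell_j\,\frac{a_j+b_j}2+O(\eta).
\end{equation}
Moreover, uniformly on compact subsets of $\mathbb{R}$ containing no turning point,
\begin{equation}\label{intensity}
\frac{|\Phi_k(x)|^2}{\|\Phi_k\|_2^2}=\sum_{j=1}^n\mu_j\mathbf{1}_{(a_j,b_j)}(x)+O(\eta+\sqrt\epsilon).
\end{equation}
The weights $\mu_j$ are bounded below independently of $k$ and $\epsilon$.
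\end{thm}

\begin{proof}
Write $\Pi=-iq/(\zeta-\zeta_k)+q_0+O(\zeta-\zeta_k)$. By \eqref{Phi} and $\tilde\zeta_k-\zeta_k=O(\eta)$, the polar parts of $pgW$ and $\Pi$ differ by $O(\eta)$ on $|\zeta-\zeta_k|=\delta$. By \eqref{WPi} so do their regular parts, on the circle and hence inside it. Evaluating at $\tilde\zeta_k$ and using \eqref{laurent} gives $(x+\gamma_k)(q+O(\eta))=q_0+O(\eta)$ on $\mathcal{D}$. Hence $\gamma_k$ is bounded, and
\begin{equation}\label{q0}
\|(x+\gamma_k)q-q_0\|=O(\eta).
\end{equation}

To compare coefficients, let $s_J:=\sum_{j\in J}a_j+\sum_{j\notin J}b_j$, and let $t_J$ be the corresponding sum of squares. Put
\[
\Delta(\zeta):=\sum_Jc_J\z(0)^Je^{-i\zeta s_J}=e^{-i\zeta s_\emptyset}D(\zeta),\qquad
\Delta_2(\zeta):=\sum_Jt_Jc_J\z(0)^Je^{-i\zeta s_J}.
\]
The product in \eqref{Z} is $x^n-s_Jx^{n-1}+\frac12(s_J^2-t_J)x^{n-2}+\cdots$, so
\[
\Pi=x^n-i\frac{\Delta'}\Delta x^{n-1}-\frac{\Delta''+\Delta_2}{2\Delta}x^{n-2}+\cdots,
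\]
where the third term vanishes if $n=1$. With all functions evaluated at $\zeta_k$,
\[
q=x^{n-1}-i\frac{\Delta''+\Delta_2}{2\Delta'}x^{n-2}+\cdots,\qquad
q_0=x^n-i\frac{\Delta''}{2\Delta'}x^{n-1}+\cdots.
\]
The coefficient of $x^{n-1}$ in \eqref{q0} gives $\gamma_k=i\Delta_2/(2\Delta')+O(\eta)$. Since $D(\zeta_k)=0$,
\[
\Delta'=ie^{-i\zeta_ks_\emptyset}\sum_j\ell_jz_j\partial_jZ,\qquad
\Delta_2=-e^{-i\zeta_ks_\emptyset}\sum_j(b_j^2-a_j^2)z_j\partial_jZ,
\]
and \eqref{gamma} follows.

On the circle, properties 2--4 of Proposition~\ref{prop-main} determine $\sqrt\epsilon\,\Theta W$ up to $O(\eta+\sqrt\epsilon)$. It is zero outside the wells, and in the $j$th well it is $i\sqrt{2\pi|\Lambda|}\,e^{-i\vartheta(a_j)}\Pi(a_j)/|P'(a_j)|^{1/2}$. Integrating in $\zeta$ and using \eqref{mu}, we find that $\epsilon|\Phi_k|^2$ is $0$ or $2\pi|\Lambda|\mu_j$ respectively, with the same error. Dividing by $\epsilon\|\Phi_k\|_2^2=2\pi|\lambda_k|$ gives \eqref{intensity}. Finally, $\mu_j$ is positive and continuous on the compact zero set of $Z$ in the torus.
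\end{proof}

\section{Elementary Examples}

\paragraph{Two wells}
Let $\Lambda<0$, $n=2$, $c:=c_{12}$, and $\varphi_j:=\phi_j+\zeta\ell_j$. Then $Z=1+c(z_1+z_2)+z_1z_2$, and $D(\zeta)=0$ reads
\[
\cos\frac{\varphi_1+\varphi_2}2+c\cos\frac{\varphi_1-\varphi_2}2=0.
\]
Separate quantization of the wells would correspond to $c=1$. If $u_0$ is even, with wells $(-b,-a)$ and $(a,b)$, then $\varphi_1=\varphi_2$ and $c=2\sqrt{ab}/(a+b)$. The eigenvalues then form pairs with splitting
\[
\frac{2\epsilon}{b-a}\arcsin\frac{b-a}{b+a}+O(\epsilon\eta).
\]
The leading term does not depend on the height of the barrier between the wells. For a Schr\"odinger operator the corresponding splitting is exponentially small.

\paragraph{Phase constants without a limit}
For two wells, a zero of $Z$ on the torus has $z_2=-(1+cz_1)/(c+z_1)$. Hence $\mu_1/\mu_2=(1-c^2)/|c+z_1|^2$, which takes every value between $(1-c)/(1+c)$ and $(1+c)/(1-c)$. If $S_1/S_2$ is irrational, each such zero is a limit point of $\z(0)$ as $\epsilon\to0$. By \eqref{gamma}, the phase constant of the eigenvalue nearest $\Lambda$ then has a whole interval of limit points. For one well it converges to $-(a_1+b_1)/2$, as in \cite{MX,MW}.

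\paragraph{Resonant reflection}
Let $\Lambda>0$ be regular with turning points $\pm1$ and $\pm2$. Then $n=1$, $\kappa_1=1/3$, and
\[
\frac{\epsilon|\beta(\Lambda)|^2}{2\pi\Lambda}=2+4\,\R\frac{e^{i\phi_1}}{3+e^{i\phi_1}}+O(\eta).
\]
Formula \eqref{Matsuno} predicts the value $2$, whereas the limit points fill the interval $[0,3]$.

\appendix
\section*{Appendices}
\renewcommand*{\thesection}{\Alph{section}}

\section{Proof of Proposition~\ref{prop-main}}\label{app-main}

Unless $u_0$ is smooth, we may assume that $\eta\ge\sqrt\epsilon$. We use \eqref{ode} in the form
\begin{equation}\label{ode2}
(\Theta W)'=-\frac i\epsilon\Theta\Psi,\qquad|\Theta(x)|=e^{x\,\I\zeta}.
\end{equation}

\subsection{Oscillatory Integrals}

Define a seminorm by
\[
[F]:=\sup_B\Big(\max_B|\Theta|\Big)^{-1}\Big|\int_B\Theta F\,dx\Big|,
\]
where $B$ runs over compact intervals. For $1\le L\le\epsilon^{-1/2}$, let $\Omega_L$ be the set of points at distance at least $L\sqrt\epsilon$ from the turning points. On $\Omega_L$ the function $1/w=(1+x^2)^d/(\Lambda pR)$ has supremum and total variation $O(1/(L\sqrt\epsilon))$. The same holds for $1/h'=1/(w+\epsilon\zeta)$, because $|\epsilon\zeta|\le|w|/2$ there. One integration by parts gives
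\begin{equation}\label{nonstat}
\Big|\int_{B\cap\Omega_L}\Theta F\,dx\Big|\le\frac{C\sqrt\epsilon}L\|F\|_{BV}\max_B|\Theta|.
\end{equation}
Taking $L=1$ and estimating the remaining integral trivially, we obtain the second of the bounds
\begin{equation}\label{vdc}
[F]\le\|F\|_{L^1(\mathbb{R})},\qquad[F]\le C\sqrt\epsilon\,\|F\|_{BV}.
\end{equation}

Let $F\in X$ have compact support in $\mathbb{R}$ containing only one turning point $y$. Then
\begin{equation}\label{stat}
\frac1{\sqrt\epsilon}\int\Theta F\,dx=\sqrt{\frac{2\pi}{|u_0'(y)|}}\;e^{-\frac{i\pi}4\sign(u_0'(y))}\Theta(y)F(y)+o(1)\|F\|_X.
\end{equation}
Indeed, with $x=y+\sqrt\epsilon\,s$ we have $\Theta(x)/\Theta(y)\to e^{-iu_0'(y)s^2/2}$ uniformly for $|s|\le L$, and \eqref{nonstat} allows us to let $L\to\infty$. If $u_0$ and $F$ are smooth, the usual method of stationary phase gives the error $O(\epsilon)$.

\subsection{A Hankel Estimate}

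For $\omega\in X$ and $W\in H^\infty(\mathbb{C}^+)$ we have
\begin{equation}\label{hankel}
\|\mathcal{P}_-(\omega W)\|_X\le C\|\omega\|_X\|W\|_\infty.
\end{equation}
This is a form of Calder\'on's commutator estimate \cite{Calderon}, and we recall the short proof. Let $S$ be a polynomial in $\tau$ with $S(0)=0$. Define $T$ in the disc by $T(0)=0$ and $\partial_\tau T=W\partial_\tau S$. Let $r'$ be the exponent conjugate to $r$. By the Littlewood-Paley theorem \cite[Chapter XIV]{Zygmund}, the $L^{r'}(\mathbb{T})$ norm of an analytic function $T$ with $T(0)=0$ is comparable to that of $(\int_0^1(1-\varrho)|\partial_\tau T(\varrho e^{it})|^2d\varrho)^{1/2}$. Hence $\|T\|_{r'}\le C\|W\|_\infty\|S\|_{r'}$. Since
\[
\int_{\mathbb{T}}\mathcal{P}_-(\omega W)\,\partial_tS\,dt=\int_{\mathbb{T}}\omega\,\partial_tT\,dt=-\int_{\mathbb{T}}T\,\partial_t\omega\,dt,
\]
duality and the boundedness of $\mathcal{P}_-$ on $L^{r'}$ give \eqref{hankel}.

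\subsection{Construction of the Polynomial}

Let $W$ be the Jost solution and $\omega\in X$. Let $c$ be the mean of $W\partial_t\omega$ over $\mathbb{T}$, and let $Y\in X$ be the primitive in $t$ of $W\partial_t\omega-c$ with mean zero. Then $\omega W'=(\omega W-Y)'-2c/(1+x^2)$. Therefore
\begin{equation}\label{split}
\omega\,(iW'+\zeta W)=U_-'+V_-+U_+'+V_+,
\end{equation}
where, with $F:=\mathcal{P}_-(\omega W)$,
\begin{align*}
U_-&:=i\mathcal{P}_-(\omega W-Y),&V_-&:=\zeta(F-F(\infty))-\frac c{x-i},\\
U_+&:=i(\omega W-Y)-U_-,&V_+&:=\zeta(\omega W-F+F(\infty))+\frac c{x+i}.
\end{align*}
These functions are linear in $\omega$, and $U_\pm,V_\pm\in H^\infty(\mathbb{C}^\pm)$. By \eqref{hankel},
\begin{equation}\label{UV}
\|U_-\|_X+\|V_-\|_X+\|U_+\|_\infty+\|V_+\|_\infty\le C\|\omega\|_X\|W\|_\infty.
\end{equation}
Write $W=\sum_{k\ge0}W_k\tau^k$ and $\|W\|_*:=\sup_k(1+k)^{-2}|W_k|\le\|W\|_\infty$. If $\omega\in C^\infty(\mathbb{T})$, its Fourier coefficients decay rapidly. Multiplying the series shows that for every $m$ and every compact $\mathcal{D}\subset\mathbb{C}^+$,
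\begin{equation}\label{UVsmooth}
\|U_-\|_{C^m(\mathbb{T})}+\|V_-\|_{C^m(\mathbb{T})}+\max_{\mathcal{D}}\big(|U_+'|+|V_+|\big)\le C_{\omega,m,\mathcal{D}}\|W\|_*.
\end{equation}

Now take $\omega=1/G^*$. Multiply $\Psi=wW+\epsilon(iW'+\zeta W)$ by $(x-i)^d\omega=1/g^*$. By \eqref{factor} and \eqref{split},
\[
(x-i)^d\big(\omega\Psi-\epsilon(U_-'+V_-)\big)=\Lambda pgW+\epsilon(x-i)^d(U_+'+V_+).
\]
As tempered distributions, the two sides have Fourier transforms supported in $(-\infty,0]$ and $[0,\infty)$ respectively. They therefore equal a polynomial. The second factor on the left is the sum of $\lambda$, a function vanishing at infinity, and an element of $L^1+L^2$. So this polynomial is $\lambda Q$ with $Q$ monic of degree $d$. We have obtained the exact identities
\begin{align}
\Psi&=\lambda g^*Q+\epsilon E,\qquad E:=G^*(U_-'+V_-),\label{exact1}\\
\Lambda pgW&=\lambda Q-\epsilon(x-i)^d(U_+'+V_+).\label{exact2}
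\end{align}
The first holds almost everywhere on $\mathbb{R}$, and the second holds in $\mathbb{C}^+$.

\subsection{A Priori Bounds}

Given $\delta>0$, split $\omega$ into a trigonometric polynomial and a remainder of norm at most $\delta$ in $X$. Split $U_-$ and $V_-$ accordingly. Applying \eqref{UVsmooth} to the first part and \eqref{UV} to the second, we find from \eqref{vdc} that
\[
[E]\le(C_\delta\sqrt\epsilon+C\delta)\|W\|_\infty.
\]
Hence $[E]=o(1)\|W\|_\infty$. This is uniform on a compact family, for which finitely many trigonometric polynomials suffice for each $\delta$.

Integrate \eqref{ode2} from $x_0$ to $x$. Let $x_0\to-\infty$ if $\I\zeta\ge0$, and $x_0\to+\infty$ otherwise. In either case $W(x_0)\to1$, so \eqref{exact1} and \eqref{vdc} give
\[
\|W\|_\infty\le1+\epsilon^{-1}[\Psi]\le1+C\epsilon^{-1/2}\|Q\|+[E].
\]
We absorb the last term and use $\|Q\|\ge1$ to conclude that
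\begin{equation}\label{apriori}
\sqrt\epsilon\,\|W\|_\infty\le C\|Q\|,\qquad\sqrt\epsilon\,[E]\le C\eta\|Q\|,
\end{equation}
so far with some $\eta\to0$.

For smooth $u_0$ we improve the second bound. Divide \eqref{exact2} by $(x+i)^d$. The function $p/(x+i)^{2d}$ is a polynomial in $\tau$ whose zeros are simple and lie on $\mathbb{T}$, so its modulus is at least a constant times $1-|\tau|$. Also $|U_+'|\le\|U_+\|_\infty/\I x\le4\|U_+\|_\infty/(1-|\tau|)$. By \eqref{UV} and the first bound in \eqref{apriori}, $|W|\le C\|Q\|(1-|\tau|)^{-2}$ in the disc. Cauchy's estimates give $\|W\|_*\le C\|Q\|$. Since $\omega$ is now smooth, \eqref{UVsmooth} gives
\begin{equation}\label{Esmooth}
\|E\|_{C^m(\mathbb{T})}\le C_m\|Q\|.
\end{equation}
By \eqref{vdc}, the bounds \eqref{apriori} then hold with $\eta=\epsilon$.

\subsection{Verification of the Properties}

For each component $I$ fix $\chi_I\in C_c^\infty(I)$ with integral $1$, and define
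\[
A_I:=\sqrt\epsilon\int\chi_I\Theta W\,dx.
\]

\paragraph{Property 1}
Use \eqref{exact2}. Its last term is $O(\sqrt\epsilon\|Q\|)$ on compact subsets of $\mathbb{C}^+$ by \eqref{UV} and \eqref{apriori}. For smooth $u_0$ it is $O(\epsilon\|Q\|)$ by \eqref{UVsmooth}.

\paragraph{Property 2}
Insert \eqref{exact1} in \eqref{ode2}. Integrals of $\Theta g^*Q$ over subintervals of a compact interval in $I$ are $O(\epsilon\|Q\|)$ by \eqref{nonstat}. With \eqref{apriori}, this shows that $\sqrt\epsilon\,\Theta W$ varies there by $O((\sqrt\epsilon+\eta)\|Q\|)$.

\paragraph{Property 3}
The function $\chi(x):=\int_{-\infty}^x(\chi_I-\chi_{I'})$ equals $1$ near $y$, and its compact support contains no other turning point. We have
\[
A_{I'}-A_I=\sqrt\epsilon\int\chi(\Theta W)'dx=-\frac{i\lambda}{\sqrt\epsilon}\int\chi\Theta g^*Q\,dx-i\sqrt\epsilon\int\chi\Theta E\,dx.
\]
After an integration by parts, the last term is $O(\sqrt\epsilon\,[E])$. To the other term apply \eqref{stat}, using $|u_0'(y)|=|\Lambda p'(y)|\,|g(y)|^2$.

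\paragraph{Property 4}
Here we use that $W$ has no negative frequencies. Choose a Schwartz function $k$ whose transform $\hat k(\xi)=\int k(s)e^{-i\xi s}ds$ has compact support in $(0,\infty)$ and equals $1$ on the values taken by $-w$ on the support of $\chi_I$. Put $k_\epsilon(s):=\epsilon^{-1}k(s/\epsilon)$ and $f:=\chi_I\Theta$. Then $\int(k_\epsilon*f)W\,dx=0$, and
\[
(k_\epsilon*f-f)(x)=\int k(s)\big(f(x-\epsilon s)-f(x)e^{iw(x)s}\big)\,ds.
\]
The $L^1$ norm in $x$ of $h(x;\Lambda)-h(x-\epsilon s;\Lambda)-\epsilon sw(x)$ is at most $\epsilon^2s^2\|u_0'\|_1$, and the amplitude $\chi_Ie^{-i\zeta x}$ is smooth. So the expression in parentheses has $L^1$ norm $O(\epsilon(|s|+s^2))$. It follows that $\|k_\epsilon*f-f\|_1=O(\epsilon)$ and $|A_I|\le C\epsilon^{3/2}\|W\|_\infty\le C\epsilon\|Q\|$.

\paragraph{Property 5}
Now $\lambda=\Lambda$. Let $W^0:=\Lambda g^*Q/w=Q/(pg)$, which tends to $1$ at infinity. By \eqref{ode2} and \eqref{exact1},
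\[
\big(\Theta(W-W^0)\big)'=-i\Theta E-\Theta(W^0)'.
\]
On a closed half-line in $I$ containing the support of $\chi_I$, integrals of the last term over intervals are $O(\|Q\|)$. For smooth $u_0$ they are $O(\epsilon\|Q\|)$, by an integration by parts. Thus $\sqrt\epsilon\,\Theta(W-W^0)$ is constant on the half-line up to $O(\eta\|Q\|)$. Its average against $\chi_I$ is $A_I+O(\epsilon^{3/2}\|Q\|)$. Its limit at $-\infty$ is $0$, and by \eqref{beta-def} its limit at $+\infty$ is $\sqrt\epsilon\,e^{-iM/\epsilon}\beta$. \qed

\section{Proof of Proposition~\ref{prop-count}}\label{app-count}

\subsection{An Oscillation Theorem}

\begin{lem}\label{lem-osc}
Let $u_0\in C_c^\infty(\mathbb{R})$ and $\epsilon>0$, and suppose that $\lambda<0$ is not an eigenvalue. Then $W(\cdot\,;\lambda)$ has no real zeros, and the increment of its argument along $\mathbb{R}$ is $2\pi$ times the number of eigenvalues below $\lambda$.
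\end{lem}

\begin{proof}
By \eqref{ode}, $W-1$ lies in every Sobolev space $H^m(\mathbb{R})$. Put $\rho:=|W|^2$. The function $W^*\Psi-\lambda$ belongs to $H^-$, and by \eqref{ode} its imaginary part is $\epsilon\rho'/2$. It therefore equals $i\epsilon\mathcal{C}^-\rho'$. Taking real parts gives an identity related to the Miura transformation of Bock and Kruskal \cite{BK}:
\[
\R\{W^*(x)\Psi(x)\}=\lambda+\frac\epsilon{2\pi}\,\pv\int_{-\infty}^\infty\frac{\rho(x)-\rho(s)}{(x-s)^2}\,ds.
\]
At a real zero of $W$ the left side would vanish and the right side would be negative. So there is no such zero. The same argument, without the term $\lambda$, shows that $\Phi_k$ has no real zeros. Hence $|\Phi_k(x)|\ge c/(1+|x|)$ for some $c>0$.

As $\lambda\to-\infty$ we have $\|W-1\|_2=O(1/|\lambda|)$ and $\|W'\|_2=O(1)$. So $W\to1$ uniformly, and the increment is zero. Between eigenvalues it is constant by continuity. For real $\lambda$ near $\lambda_k$, the main term of \eqref{laurent} is bounded away from zero on $\mathbb{R}$, while the remainder tends to zero uniformly. So $W$ has the same increment as the main term. The root of its linear factor lies in $\mathbb{C}^-$ for $\lambda<\lambda_k$ and in $\mathbb{C}^+$ for $\lambda>\lambda_k$. The increment therefore increases by $2\pi$ at each eigenvalue.
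\end{proof}

\subsection{The Winding Number}

Take $\lambda=\Lambda$ and $\epsilon$ in the given sequence, and let $\mathbf{1}:=(1,\dots,1)$. Since $Z(\mathbf{1})>0$, the localization step in the proof of Theorem~\ref{thm-eig} applies at $\zeta=0$; that step does not use Proposition~\ref{prop-count}. Thus $\Lambda$ is not an eigenvalue, and $Q\to\Pi(\cdot\,;\mathbf{1})$. By \eqref{exact1} and \eqref{Esmooth},
\[
\Psi\to\Psi^0:=\Lambda g^*\Pi(\cdot\,;\mathbf{1})\quad\text{in }C^2(\mathbb{T}).
\]
The real polynomial $\Pi(\cdot\,;\mathbf{1})$ has no zeros on $\{w\le0\}$. Indeed, at each point of that set the nonzero products in \eqref{Z} have a common sign, and there is at least one of them.

Let $\sigma(x)$ be the smaller of $1$ and the distance from $x$ to the turning points. Integrate $(\Theta(W-\Psi/w))'=-\Theta(\Psi/w)'$ by parts, from a point of $I$ to $x$, and average the initial point against $\chi_I$. This gives
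\begin{equation}\label{outer}
W=\frac\Psi w+\frac{A_I}{\sqrt\epsilon}\,e^{ih/\epsilon}+O(\epsilon\sigma^{-3})\quad\text{on }I.
\end{equation}
By Proposition~\ref{prop-main}, $A_I=O(\epsilon)$ outside the wells, and $|A_I|$ is bounded below in the wells. Fix a large $L$, and remove from $\mathbb{R}$ the intervals $|x-y|<L\sqrt{\epsilon/|u_0'(y)|}$ around the turning points. On the remaining set,
\begin{equation}\label{two}
W=\begin{cases}
(\Psi^0/w)\,(1+o(1)+O(L^{-2})),&w<0,\\
\epsilon^{-1/2}A_Ie^{ih/\epsilon}\,(1+O(L^{-1})),&w>0.
\end{cases}
\end{equation}

Near $a_j$ put $x=a_j+s\sqrt{\epsilon/u_0'(a_j)}$. By \eqref{ode} and \eqref{outer}, $\sqrt{\epsilon u_0'(a_j)}\,W/\Psi^0(a_j)$ converges locally uniformly in $s$ to the unique solution of $iF_s+sF=1$ that tends to zero at $-\infty$. This solution is $F=-e^{i\pi/4}\mathcal{I}$, where
\[
\mathcal{I}(s):=\int_0^\infty\exp\big(e^{i\pi/4}sv-v^2/2\big)\,dv.
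\]
The Laplace transform of $e^{-v^2/2}$ is bounded in the closed right half-plane and has positive real part on its boundary. Hence $\R\mathcal{I}(s)>0$ for $s\le0$. Since $\mathcal{I}(s)\sim e^{-i\pi/4}/|s|$ as $s\to-\infty$, the increment of $\arg\mathcal{I}$ on $(-\infty,0]$ is $\pi/4$. For $s\ge0$ we have
\[
\mathcal{I}(s)=\sqrt{2\pi}\,e^{is^2/2}-\mathcal{I}(-s),\qquad|\mathcal{I}(-s)|\le\sqrt{\pi/2}.
\]
So $F$ has no real zeros, and the increment of its argument on $[-L,L]$ is $L^2/2+\pi/4+O(1/L)$. Here $L^2/2$ is the limit of the increment of $h/\epsilon$ over $0\le s\le L$. Considering $\overline{W(-x)}$ gives the same increment near $b_j$.

By \eqref{two}, the $j$th well and its two transition intervals thus contribute $S_j/\epsilon+\pi/2$ to the increment of $\arg W$, up to $o(1)+O(1/L)$. With the same error, the rest of the line contributes the increment of $-\arg g$ over $\{w<0\}$. By \eqref{argg} this is
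\[
-n\pi+\sum_{j=1}^n\Big(\psi(b_j)-\psi(a_j)+\frac\pi2\Big).
\]
The total is $\Sigma+o(1)+O(1/L)$. Since $L$ is arbitrary, Lemma~\ref{lem-osc} completes the proof. \qed

\end{document}
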